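# On forms of affine space without rational points in characteristic zero

Claude

*Autonomous unpublished manuscript*

## §0. Introduction

We construct, over function fields of characteristic zero, varieties that become affine spaces over the algebraic closure and have no rational point.

A *form* of $\mathbb A^n$ over a field is a scheme that becomes isomorphic to $\mathbb A^n$ over a finite separable extension. Forms of the line are trivial, and Kambayashi [13] proved the same for the plane. For $n\ge 3$ their triviality is a classical open problem. In dimension three it is known in the presence of a suitable group action or derivation [10; §6].

The least one could ask of a form is that it has a rational point. It has one over a finite field by the trace formula, over $\mathbb R$ by Smith theory, and over the function field of a complex curve as a consequence of [9]. The question is tied to Serre's problem on rational fixed points; see Haution [11]. The recent counterexamples to cancellation and to the Dolgachev–Weisfeiler conjecture [17], [5] do not decide it, since they are stably trivial.

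**Theorem.** *There exist integers $d,n$ and a form $X$ of $\mathbb A^n$ over $\mathbb Q(t_1,\dots,t_d)$ that has no point over $\Omega(t_1,\dots,t_d)((\varepsilon))$, for any field $\Omega$ of characteristic zero.*

**Corollary.** *Let $K$ be a finitely generated field of transcendence degree $>d$ over a field of characteristic zero.*

1. *There is a form of $\mathbb A^n$ over $K$ without rational points.*
2. *Some finite group acts on an affine space over $K$ without rational fixed points, although the action is linearizable over $\overline K$.*
3. *Over a dense Zariski open subset of $\mathbb C^d$ there is an étale locally trivial $\mathbb A^n$-bundle without rational sections.*

In particular, the assertion of [18] that all forms are trivial is false. We have not computed $d$ and $n$. The method needs anisotropic quadratic forms of large rank, so it leaves the question open over number fields, $p$-adic fields and $\mathbb C(t_1,t_2)$.

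We start from a quadric bundle $q(w)=H(y,z)$ over the plane. It has no rational point for a reason of parity of valuations, as in the examples of Colliot-Thélène and Coray [8]. A smooth model of it is geometrically a wedge of spheres. We remove from this model a Galois-stable family of affine spaces whose classes form a basis of its reduced cohomology. These affine spaces meet, so we first separate them by an algebraic version of the Whitney trick. An exchange argument then shows that a high suspension of the result is an affine space. Finally, this suspension can be taken with an anisotropic quadratic form, so that no rational point appears.

The tools are affine modifications [12], Asanuma's theorem on affine fibrations [1], an acyclic complex of Oliver and Segev [16], and the homotopy classification of maps to even-dimensional quadrics [3], [6], [15]. Our suspensions are variants of those in [2] and [4]. The analogy between modifications and handles is discussed in [5]. The Theorem is obtained by combining Propositions 2, 4 and 5.

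*Conventions*

(i) Fields have characteristic zero. A *variety* is a smooth equidimensional affine scheme of finite type over a field. We write $X\approx Y$ if $X\times\mathbb A^i\cong Y\times \mathbb A^j$ for some $i,j$. From now on, $X$ is called *trivial* if $X\approx\mathrm{pt}$. Vector bundles on a trivial variety are trivial, by the Quillen–Suslin theorem. A variety is *framed* if its tangent bundle is stably trivial.

(ii) A *fibration* is a morphism of varieties $X\to Y$ whose fibre over every scheme-theoretic point is trivial over the residue field and has dimension $\dim X-\dim Y$. It is flat, hence smooth. By Noetherian induction, a single factor $\mathbb A^m$ turns all its fibres into affine spaces. Asanuma's theorem [1; Corollary 3.5] then says that some $X\times \mathbb A^m$ is isomorphic over $Y$ to a vector bundle. Hence $X$ is trivial if $Y$ is trivial, and $X\approx Y$ over $Y$ if both are framed.

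(iii) If $I/I^2$ is generated by $h=(h_1,\dots,h_n)$, then $I=(h,e)$ with $e(1-e)\in(h)$. For a new variable $u$ we have $I+(u)=(h,\,e+(1-e)u)$ (cf. [14]). So if $A\subset B$ is a closed embedding of framed varieties, then $A\times 0$ is a complete intersection in $B\times\mathbb A^N$ for large $N$.

## §1. The quadric bundle

Let $\Gamma=SL_2(\mathbb F_8)$. For a finite set $S$ put $M(S)=\mathbb Z^S/\mathbb Z\sum_s[s]$. A family of subsets $\sigma\subset S$ is a *basis* if the vectors $\sum_{s\in\sigma}[s]$ form a basis of $M(S)$. A *standard* basis consists of all singletons but one.

**Proposition 1.** *There are a finite $\Gamma$-set $S$ and a $\Gamma$-stable basis $T$ with the following properties.*

*(a) The orbits in $S$ have length at least $9$. The orbits in $T$, and the orbits of two-element subsets of $S$ or of $T$, have even length.*

*(b) $T$ is joined to a standard basis by a chain of bases in which one member is changed at a time.*

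*Proof.* By [16; Example 3.4], $\Gamma$ acts on an acyclic $2$-complex with the following cells. The vertex set $S_0$ consists of $\mathbb P^1(\mathbb F_8)$ and two orbits of lengths $28$ and $36$. The edge set $T_1$ has orbits of lengths $72,252,252$. There is one free orbit of $2$-cells.

Since $9+28-36=1$, changing signs on the orbit of length $36$ identifies the kernel of the augmentation $\mathbb Z^{S_0}\to\mathbb Z$ with $M(S_0)$. So $\mathbb Z^{T_1}$ is an extension of $M(S_0)$ by $\mathbb Z\Gamma$. The same holds for $M(S_1)$, where $S_1=S_0\sqcup\Gamma$. Such extensions split, as one sees by dualizing. Hence $M(S_1)$ has a basis permuted like $T_1$. Represent each of its vectors by the unique multiset in $S_1$ that misses some point.

For each occurrence of a point $s$ in one of these multisets, adjoin to $S_1$ a pair of new points $\nu,\nu'$. Adjoin also many spare pairs $\nu,\nu'$, permuted freely. This defines $S$. Let $T$ consist of sets of three kinds:

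1. $\{\nu,\nu'\}$, for every pair;
2. $\{\nu',s\}$ for a pair attached to $s$, and $\{\nu'\}$ for a spare pair;
3. for each multiset, the set of its points $\nu$.

The quotient of $M(S)$ by the sets of the first two kinds is $M(S_1)$, and $[\nu]$ maps to $[s]$ or to $0$. So $T$ is a basis. All orbits in $S$ and $T$, except $\mathbb P^1(\mathbb F_8)$, have length divisible by $4$. The $36$ two-element subsets of $\mathbb P^1(\mathbb F_8)$ form one orbit. This gives (a).

If $\nu$ lies in no set of the third kind, its set of the second kind may be replaced by $\{\nu'\}$ or by any $\{\nu',s\}$ with $s\in S_1$. Using spare pairs, we can therefore carry out any change of one vector in a basis of $M(S_1)$. Any two bases of a lattice are joined by such changes. With enough spare pairs we thus reach a basis whose sets of the third kind are singletons in $S_1$. We then replace each set of the second kind by $\{\nu'\}$, and each $\{\nu,\nu'\}$ by $\{\nu\}$. ∎

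Let $L_1=\mathbb Q(\alpha,\beta,x_\gamma\ (\gamma\in\Gamma))$ and $k_1=L_1^\Gamma$. Let $D$ be the quaternion algebra $(\alpha,\beta)$, and $C$ its conic. Let $k_0$ be the function field of
$$\prod_\Delta R_{L_1^\Delta/k_1}C,$$
where $\Delta$ runs over the subgroups of even index. Then $L_0=L_1k_0$ is Galois over $k_0$ with group $\Gamma$, and *every intermediate field of even degree splits $D$.*

On the other hand, $D$ is not split by $k_0$. Indeed, the kernel of $\mathrm{Br}(k_1)\to\mathrm{Br}(k_0)$ consists of the obstructions to descending the Galois-invariant line bundles on the product. These bundles are generated by the $\mathcal O(1,\dots,1)$ of the factors. They have even degree on the diagonal copy of $C$, so their obstructions vanish. The same argument applies to $k_0\Omega=\mathrm{Frac}(k_0\otimes_{\mathbb Q}\Omega)$.

Choose equivariant families $(\theta_s)$ and $(\kappa_s)$ in $L_0$, indexed by $S$, with the $\theta_s$ distinct. Let $\kappa(\theta)\in k_0[\theta]$ satisfy $\kappa(\theta_s)=\kappa_s$. Put
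$$P_\sigma(\theta)=\prod_{s\in\sigma}(\theta-\theta_s),\qquad P=P_S,$$
$$\phi=(y+\theta z)^2+z+\kappa(\theta),\qquad \phi_s=\phi|_{\theta=\theta_s},\qquad H=\prod_s\phi_s\in k_0[y,z].$$
With $\delta=\theta_s-\theta_{s'}$, the $z$-coordinates of the common zeros of $\phi_s$ and $\phi_{s'}$ are roots of
$$\delta^4z^4+4\delta^2z^3+2\delta^2(\kappa_s+\kappa_{s'})z^2+(\kappa_s-\kappa_{s'})^2 .$$
No root is independent of $\kappa_{s'}$. So for general $(\kappa_s)$ the quartics of distinct pairs are coprime, and moreover
$$\kappa_s\notin k_0+k_0\theta_s+k_0\theta_s^2. \tag{1.1}$$
Let $R\in k_0[z]$ be the squarefree part of the product of the quartics. A root of $R$ determines its pair $\{s,s'\}$. By Proposition 1(a), *$D$ splits over $k_0[z]/(R)$.*

We work over $k=k_0(\tau_1,\dots,\tau_l)$, adjoining new indeterminates $\tau_j$ whenever they are needed.

**Proposition 2.** *Let the $m_j$ be distinct non-constant squarefree monomials in $\tau_1,\dots,\tau_l$. Over $k\Omega((\varepsilon))$, the polynomial $R$ has no root, and the equation*
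$$H(y,z)=\sum_j m_j\,\mathrm{Nrd}(w_j),\qquad w_j\in D,$$
*has no solution.*

*Proof.* This field has a valuation $v$ with group $\mathbb Z^{l+1}$ and residue field $k_0\Omega$, for which the $v(\tau_j)$ are independent modulo $2$. Since $D$ is a division algebra over the residue field, it stays a division algebra, and nonzero reduced norms have even valuation. So $R$ has no root, and the right side is zero or has valuation outside $2\mathbb Z^{l+1}$.

The extension obtained by adjoining $L_0$ is unramified. If $y,z$ are integral, each $\phi_s$ is a unit by (1.1). Otherwise $v(\phi_s)=2\min(v(y),v(z))$. So $H(y,z)$ is nonzero and has even valuation. ∎

## §2. Modifications and suspensions

In this section all varieties are framed. Let $I=(f_1,\dots,f_c)$ be an ideal on $Y$, and let $g=(g_1,\dots,g_m)$ be functions. We put
$$Y\{g\in I\}=\Bigl\{(y,b)\in Y\times\mathbb A^{mc}\ ;\ g_j(y)=\sum_i b_{ji}f_i(y)\Bigr\}.$$
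Up to $\approx$ over $Y$, this depends only on $I$ and on $g$ modulo $I$. It is an affine bundle over $Y\setminus V(I)$. By the Jacobian criterion, it is a framed variety whenever $g:V(I)\to\mathbb A^m$ is smooth along $g=0$.

For a closed subscheme $B$ we write $Y-B=Y\{1\in I_B\}$. This is an affine bundle over $Y\setminus B$. A finite disjoint union is removed one member at a time.

An *$r$-fold suspension* of $F$ is a variety $X$ with a smooth morphism $a:X\to\mathbb A^r$ such that $a^{-1}(0)\approx F$ and the fibres over all other scheme-theoretic points are trivial. If $F\subset\mathbb A^N$ is the complete intersection of $f_1,\dots,f_c$, we have the *standard* suspension
$$\{f_i(x)=a\cdot b_i\quad(i=1,\dots,c)\},\qquad a,b_i\in\mathbb A^r.$$

**Lemma 1.** *Any two $r$-fold suspensions of $F$ are equivalent under $\approx$.*

*Proof.* We may assume $a^{-1}(0)=F$. Extend $F\subset \mathbb A^N$ to $\iota:X\to\mathbb A^N$, and write $f_i\circ\iota=a\cdot\beta_i$. For an $N\times r$ matrix $\omega$ we have $f_i(\iota+\omega a)=a\cdot b_i'$, with $b'_i\equiv\beta_i+df_i\,\omega$ modulo $(a)$. Let $\gamma_1,\dots,\gamma_c$ be skew $r\times r$ matrices, and consider the map to the standard suspension
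$$(p,\omega,\gamma)\longmapsto(\iota(p)+\omega a,\ a,\ b'_i+\gamma_ia).$$
A fibre with $a\neq0$ is an iterated affine bundle over $X_a$. In a fibre with $a=0$, the point $p$ is determined, $\omega$ ranges over an affine subspace, and $\gamma$ is free. Both have dimension $r\dim F+c\binom r2$. So the map is a fibration. ∎

We write $\Sigma^rF$ for any $r$-fold suspension. The standard one shows that $\Sigma^r\Sigma^{r'}F\approx\Sigma^{r+r'}F$, and that a suspension of a trivial variety is trivial. We write $F\sim F'$ if $\Sigma^rF\approx\Sigma^{r'}F'$ for some $r,r'$. Thus $F\sim\mathrm{pt}$ means that $\Sigma^rF$ is trivial for all large $r$. If $X$ is a suspension with zero fibre $F$, then
$$X\{g\in I+(a)\}\ \text{ is a suspension of }\ F\{g\in I\}. \tag{2.1}$$
Pull-back of Chow groups along a flat morphism with trivial fibres is surjective. Hence
$$CH^{j-r}(F)\to CH^j(X)\ \text{ is surjective for } j>0. \tag{2.2}$$

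For the rest of the section the field is algebraically closed.

**Lemma 2.** *Let $K\subset Y$ be a closed subscheme, and $g$ a function. Suppose that $K\times\mathbb A^j\cong A\times\mathbb A^1$ for some $j$ and some scheme $A$, with $g$ the second projection. Then $Y\{g\in I_K\}\sim Y$. Moreover, pull-back from $Y$ is surjective on Chow groups.*

*Proof.* We may assume $j=0$. Embed $Y$ in $\mathbb A^N$ by lifts of generators of $\mathcal O(A)$, sufficiently many functions vanishing on $K$, and $x_N=g$. Then $K$ is invariant under translation of $x_N$. We may assume that $Y$ is the complete intersection of $f=(f_1,\dots,f_c)$.

Take $X=\Sigma^cY=\{f(x)=Za\}$, where $Z$ is a $c\times c$ matrix, and put $I=I_K+(a)$. There are two families of automorphisms of $X$ preserving $I$.

The first is $x\mapsto x+\omega a$, with $Z$ corrected so as to preserve the equation. Modulo $I$, it fixes $g$ and sends $Z$ to $Z+df\,\omega$.

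The second is $x\mapsto x'=x+\lambda\det(Z)\,\mathbf e_N$, with $Z$ fixed and
$$a\mapsto a+\mathrm{adj}(Z)\,\frac{f(x')-f(x)}{\det Z}.$$
The fraction has entries in $I_K$, because $I_K$ is stable under $\partial/\partial x_N$. This family sends $g$ to $g+\lambda\det Z$.

Adjoin $\omega$ as free variables, and apply the first family to $X\{g,\,Z-1\in I\}$. The condition $Z-1\in I$ becomes a linear system, everywhere of full rank, in $\omega$ and its own auxiliary variables. So $X\{g,\,Z-1\in I\}\approx X\{g\in I\}$, and likewise $X\{Z-1\in I\}\approx X$. On $X\{Z-1\in I\}$ the second family turns $g\in I$ into $g+\lambda\in I$, which determines $\lambda$. Hence
$$X\{g\in I\}\approx X\{g,\,Z-1\in I\}\approx X\{Z-1\in I\}\approx X,$$
and (2.1) gives the first assertion.

The second follows from the localization sequence. Over $Y\setminus K$ the map is an affine bundle, and for $A'\subset A$ the pull-back of $[A'\times\mathbb A^1]$ is the class of $A'$ times an affine space. ∎

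Let $B\subset Y$ be a closed subvariety, and $A\to B$ a morphism of varieties. Embed $A$ in $B\times\mathbb A^N$, over $B$, as the complete intersection of functions $g$. We put
$$Y[A\to B]=(Y\times\mathbb A^N)\{g\in I_B\}.$$

**Lemma 3.** *(a) $Y[A\to B]$ is well defined up to $\approx$.*

*(b) Two morphisms joined by a homotopy $A\times\mathbb A^1\to B$ give the same variety up to $\sim$.*

*(c) If $A$ and $B$ are trivial, then $Y[A\to B]\sim Y$.*

*Proof.* (a) Adding a coordinate to the embedding adds an equation that can be solved for this coordinate. It remains to change the generators. Let $f$ generate $I_B$, and write $g'=Mg+M'f$, with $M$ invertible along $A$. With skew matrices $\gamma_j$, the map $(b,\gamma)\mapsto Mb+M'+(\gamma_jf)_j$ is a fibration, as in Lemma 1.

(b) Both are obtained from $Y[A\times\mathbb A^1_\lambda\to B]$, by imposing $\lambda\in I_B$ and $\lambda-1\in I_B$ respectively. Apply Lemma 2.

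(c) Choose a point of $A$. After multiplying $A$ by an affine space, repeated use of Lemma 2 gives $Y[A\to B]\sim Y[\mathrm{pt}\to B]$. The same holds for $Y=Y[B\to B]$, with the same point of $B$. ∎

**Proposition 3.** *Let $B,B'\subset Y$ be trivial closed subvarieties of codimension $n$. If $Y-B\sim \mathrm{pt}$ and $[B']$ generates $CH^n(Y)$, then $Y-B'\sim\mathrm{pt}$.*

*Proof.* By (2.1) and (2.2) we may suspend, and so assume that $Y-B$ is trivial and $n\ge2$. Put
$$Q=\{h\cdot h'=e(1-e),\ s=0\}\subset\mathbb A^{2n+2}_{(h,h',e,s)},\qquad C=Q\cap\{h=e=0\}.$$
The conormal bundle of $B$ is trivial. So Convention (iii) gives a morphism $\varphi_B:Y\to Q$ with $\varphi_B^{-1}(C)=B$, as in [7]. Define $\varphi_{B'}$ in the same way. For $\varphi:Y\to Q$ put $M(\varphi)=\mathbb A^{2n+2}[Y\to Q]$.

**Claim.** *$M(\varphi_B)\sim Y-B$ and $M(\varphi_{B'})\sim Y-B'$.*

*Proof.* We treat $B$, using only that it is trivial. The closed subscheme $\{h=e=0\}$ of $M(\varphi_B)$ is a suspension of $B$ by means of $s$. So it is trivial, and so is its divisor $s=1$. By Lemma 3(c),
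$$M(\varphi_B)\sim M(\varphi_B)\{1-s\in(h,e)\}=V[\,Y-B\to Q-C\,],$$
where $V=\mathbb A^{2n+2}\{1-s\in(h,e)\}$ is an affine space.

The map $h:Q-C\to\mathbb A^n$ is a fibration. After multiplying by affine spaces, we may therefore assume $Q-C\cong\mathbb A^m$. An automorphism of $V\times\mathbb A^m$ moves $(Q-C)\times 0$ to the graph of this isomorphism, and a second one moves the graph to $0\times\mathbb A^m$. So $(V\times\mathbb A^m)[Y-B\to Q-C]$ is a suspension of $Y-B$. By (2.1), it is also a suspension of $V[Y-B\to Q-C]$. ∎

Since $Y\setminus B$ and $B$ are $\mathbb A^1$-contractible, homotopy purity gives $Y\simeq(\mathbb P^1)^{\wedge n}$. Also $Q\simeq(\mathbb P^1)^{\wedge n}$ by [3; Theorem 2.2.5]. By Morel's degree theorem [15; Corollary 6.43], $[Y,Q]_{\mathbb A^1}$ is the Grothendieck–Witt group of the field, which is $\mathbb Z$. So the class of $\varphi$ is determined by $\varphi^*[C]\in CH^n(Y)=\mathbb Z[B]$.

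We have $[B']=\pm[B]$. The involution $e\mapsto1-e$ changes the sign of $[C]$ and does not change $M(\varphi)$. So we may assume that $\varphi_B$ and $\varphi_{B'}$ have the same class. By [6; Theorem 4.2.2], two morphisms from a smooth affine scheme to $Q$ with the same class are joined by a chain of homotopies $Y\times\mathbb A^1\to Q$. Lemma 3(b) and the Claim finish the proof. ∎

## §3. Twisted suspensions

For a scheme $F$ with a function $z$, put $F^\circ=\{R(z)\ne0\}$. A *model* is a framed $k$-variety $F$ with a function $z$ such that $F^\circ$ is dense, together with a presentation
$$F^\circ=\{G=0\}\subset V,$$
where $z:V\to(\mathbb A^1)^\circ$ is a fibration.

A *block* is the space $D$ with a form $m\,\mathrm{Nrd}$, where $m$ is a monomial as in Proposition 2. Let $(W,q)$ be an orthogonal sum of blocks, of dimension $2r$. Its *double* is $W\perp\tau W$, where $\tau$ is a new indeterminate.

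For a large integer $N$, fix an isomorphism $D[z]/R^N\cong M_2(k[z]/R^N)$. It gives an isometry $\hat g$ of $W[z]/R^N$ with the split form $a\cdot b$, in which $a$ lists the first columns of the blocks. Let $k'\supset k$ be a field.

- A *frame* is an isometry of $W\otimes k'[z]$ with the split form that reduces to $\hat g$.
- An *admissible Lagrangian* is a Lagrangian direct summand of $W\otimes k'[z]$ that reduces to $\hat g^{-1}\{a=0\}$.

**Lemma 4.** *(a) There is $\psi\in D[z]$, with $\mathrm{Nrd}\,\psi\in k^\times R^N$, that has the following property. If $D\otimes k'=\mathrm{End}(\mathbb V)$ and $p\in\mathbb V$ is general, then $\psi p$ is unimodular, and $\Lambda_p=\{w\,;\ w_j\psi p=0\text{ for all }j\}$ is admissible.*

*(b) If $\Lambda$ is admissible in $W$, the double of $W$ has a frame with $\Lambda\subset\ker a$.*

*Proof.* (a) The elements of $D[z]$ whose second row vanishes modulo $R^N$ form a right ideal. It is principal, say $\psi D[z]$. Then $R^N$ divides $\mathrm{Nrd}\,\psi$, and comparison of codimensions shows that the degrees are equal. It suffices to take $p$ outside the kernels of $\psi$ at the roots of $R$.

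(b) Let $t(\lambda)$ multiply the first coordinates of $a$ and $b$ by $\lambda$ and $\lambda^{-1}$. The maps $SL_m(k'[z])\to SL_m(k'[z]/R^N)$ are surjective. So there is an isometry $g$ of $W$ with the split form such that $\ker a=\Lambda$ and $g\equiv t(\lambda)\hat g$, for some unit $\lambda$ modulo $R^N$.

The isometry $t(\lambda^2)$ lifts to $k'[z]$. Indeed, it is the product of $\mathrm{diag}(\lambda,\lambda^{-1})$ acting on the coordinates $(a^{(1)},a^{(2)})$ and on $(a^{(1)},b^{(2)})$. So $\tau W$ has an isometry $g'\equiv t(\lambda^{-1})\hat g$. Then $g\oplus g'$ differs from a frame by an element of $SL_{2r}$ acting on $a$, and dually on $b$. ∎

Let $F$ be a model. We construct a new model $F'$, its *twisted suspension* by $W$.

After multiplying by an affine space, we have $V=(\mathbb A^1)^\circ\times\mathbb A^n_x$. Multiplying $x$ and $G$ by even powers of $R$, we may assume that $x$ is regular on $F$ and that $G\in k[z,x]$. For the equation $q(w)=G$ this only rescales $w$. Embed $F$ in $\mathbb A^{1+n}\times\mathbb A^{c-1}$, over $(z,x)$, as the complete intersection of $f_1,\dots,f_c$, and write $G=\sum A_if_i$.

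Let $\widetilde X$ be the product of the standard suspension $\{f_i=a\cdot b_i\}$ with the space of skew matrices $\gamma$. Map it to $\{a\cdot b=G\}$ by
$$b=\sum A_ib_i+\gamma a. \tag{3.1}$$
Over $R\neq0$, all fibres are affine spaces of dimension $(c-1)r+\binom r2$. So, after multiplying $\widetilde X$ by an affine space,
$$\widetilde X^\circ=\{a\cdot b=G\}^\circ\times\mathbb A^m.$$
Let $\mathcal A$ be the coordinate ring of $\{a\cdot b=G\}\times\mathbb A^m$. After rescaling the coordinates of $\mathbb A^m$ by a power of $R$, we have $\mathcal O(\widetilde X)=\mathcal A[I/R^\ell]$ for some $\ell$ and some ideal $I\ni R^\ell$.

Take $N>\ell$. Let $\mathcal A_W$ be the coordinate ring of $\{q(w)=G\}\times\mathbb A^m$. The isometry $\hat g$ identifies $\mathcal A/R^\ell$ with $\mathcal A_W/R^\ell$, and so carries $I$ to an ideal $I_W$. Put
$$F'=\mathrm{Spec}\,\mathcal A_W[I_W/R^\ell],\qquad\text{so that}\qquad F'^\circ=\{G-q(w)=0\}\subset V\times W\times\mathbb A^m .$$
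The definition gives the following property.

(3.2) An isometry over $k'[z,x]$, or over a localization of it, that is congruent to $\hat g$ modulo $R^\ell$ identifies $F'$ with $\widetilde X$ over that ring. Two isometries congruent modulo $R^{\ell+1}$ give the same identification over $R=0$.

By the proof of Proposition 4(a) below, such isometries exist near $R=0$, so $F'$ is smooth. We make it framed by passing to a vector bundle that is stably inverse to its tangent bundle and trivial over $F'^\circ$. This only enlarges $m$, and we suppress the bundle from the notation.

**Proposition 4.** *(a) Let $\Lambda$ be admissible, and let $a$ be a basis of the linear forms vanishing on it. Then $a$ makes $F'$ a suspension of $F$ over $k'$, and the fibres of $(z,a)$ with $a\neq0$ are trivial. The projection $F^\circ\times\Lambda\times\mathbb A^m\to F^\circ$ extends to a fibration $a^{-1}(0)\to F$. Over $R=0$, this subscheme and this fibration do not depend on $\Lambda$.*

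*We write $B(\Lambda)\subset a^{-1}(0)$ for the preimage of a closed subscheme $B\subset F_{k'}$.*

*(b) Let $(B_i)$ be a finite Galois-stable family of disjoint irreducible closed subvarieties of $F_{\bar k}$. Suppose that each meets $F^\circ$ and has a field of definition that splits $D$. Let $W$ be the double of a double, and let $N$ be large. Then there are admissible $\Lambda_i$ such that $F'-\bigcup B_i(\Lambda_i)$ is defined over $k$ and is, over $\bar k$, an $r$-fold suspension of $F-\bigcup B_i$.*

*Proof.* (a) Complete $a$ to an isometry $g$ over $k'[z]$. Then $\hat gg^{-1}$ lies in the stabilizer of $\{a=0\}$, which is an extension of $GL_r$ by a vector group. So it lifts to a Zariski neighbourhood of $R=0$. There (3.2) identifies $F'$ with $\widetilde X$, and it matches the two maps $a$ up to an invertible matrix depending on $z$. The assertions can now be checked on $\widetilde X$ and on $F'^\circ$, where they are clear. The last one follows from (3.2).

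(b) Write $W=W'\perp\tau W'$. By Lemma 4 we can choose frames $(a,b)$ of $W'$ over the fields of the $B_i$, compatibly with the Galois action. Using $(a,\tau b)$ on $\tau W'$, we get frames $g_i$ of $W$. Put $\Lambda_i=g_i^{-1}\{a=0\}$, and let $g_0$ be one of the $g_i$.

Over $\bar k$, all the $g_i$ carry $\{(w,\sqrt{-1/\tau}\,w)\}$ to one and the same constant Lagrangian $\Delta$. It meets $\{a=0\}$ in the even codimension $r/2$. So there is $o(\rho)\in SO_{2r}(\bar k[\rho])$ with $o(0)=1$ and $o(1)\Delta=\{a=0\}$. Choose functions $\rho_i$ on $V_{\bar k}$ that are $1$ on $B_i^\circ$ and $0$ on the other $B_j^\circ$. With $\delta_i=g_ig_0^{-1}$, put
$$\mathbf g=\prod_i\bigl(o(\rho_i)\,\delta_i^{-1}\,o(\rho_i)^{-1}\,\delta_i\bigr)\cdot g_0 .$$
We have $\delta_i\equiv1$ modulo $R^N$, and the poles of the $o(\rho_i)$ along $R=0$ do not depend on $N$. So for large $N$ the isometry $\mathbf g$ is defined over $\bar k[z,x]$ and is congruent to $\hat g$ modulo $R^\ell$.

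Since $\delta_i$ preserves $\Delta$, the isometry $\mathbf g$ carries $\Lambda_i$ to $\{a=0\}$ along $B_i^\circ$. By (3.2) it identifies $F'$ with $\widetilde X$. Taking closures, we see that it identifies $B_i(\Lambda_i)$ with the preimage of $B_i$ in $\{a=0\}$. Now apply (2.1). ∎

## §4. Construction of the form

By Proposition 1(b), there is a finite index set $\mathcal T\supset T\sqcup T_0$, with subsets $\sigma_i\subset S$ for $i\in\mathcal T$, such that:

- $T_0$ indexes a standard basis;
- $T_0$ is joined to $T$ by subfamilies of $\mathcal T$ that index bases, one index being changed at a time.

For $i\in T$, let $k_i$ be the fixed field of the stabilizer of $i$. It splits $D$. For the other indices put $k_i=\bar k$. All choices below are made over $k_i$. They are Galois-equivariant on $T$, and they are the same for all $i\in T_0$. Equivariant choices in vector spaces can be taken in general position, because they are Zariski dense among all choices over $\bar k$.

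**The first suspension.** Let $F_0=\{P(\theta)=\phi=0\}\subset\mathbb A^3_{(\theta,y,z)}$. It is the disjoint union of the lines $Z_s\cong\{\phi_s=0\}$, and it is a model with $V=(\mathbb A^2)^\circ$ and $G=H$.

We first change coordinates. The functions $\theta$, $\phi$ and $\xi=y+\theta z$ are coordinates on $\mathbb A^3$. Along $Z_s$ we have $d\phi_s=d\phi-\mu(\theta,\xi)\,d\theta$ for a polynomial $\mu$. Let $\pi(\theta)$ be a multiple of $P$ with $\pi'\equiv1$ modulo $P$. Put successively
$$\phi_1=\phi-\mu\,\pi(\theta),\qquad\theta_1=\theta+\phi_1,\qquad \zeta=\phi_1-\pi(\theta_1),\qquad\eta=\theta_1+\zeta .$$
Then $(\eta,\zeta,\xi)$ are coordinates, $F_0=\{P(\eta)=\zeta=0\}$, and $d\eta=d\phi_s$ along $Z_s$. Hence
$$H=A_1P(\eta)+A_2\zeta,\quad\text{where $A_2=0$ on $F_0$ and $A_1$ has no zero on $F_0^\circ$.}\tag{4.1}$$

Let $U$ be a sum of three blocks. Let $F_1$ be the twisted suspension of $F_0$ by the double of $U$, formed with these equations. Here $r=12$. Up to factors that we suppress, every frame identifies $F_1$ with
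$$\{P(\eta)=a\cdot b_1,\ \ \zeta=a\cdot b_2\}.$$

For $i\in\mathcal T$, write $D\otimes k_i=\mathrm{End}(\mathbb V)$ and choose general $p_i\in\mathbb V$, $n_i\in\mathbb V^2$ and $\lambda_i\in k_i$. Counting $T_0$ as one index, any two $p_i$ and any three $n_i$ are then independent. By Lemma 4, choose a frame whose map $a$ vanishes on $\Lambda_{p_i}\subset U$.

On $U$ we have $a(w)=j_i(w\psi p_i)$, for a split injection $j_i$ defined on $\mathbb V^3[z]$. Choose $u_i,u_i'\in\mathbb V[z]$ such that $j_i(u_i,0)$ and $j_i(u'_i,0)$ reduce modulo $R$ to the first two unit vectors. Put
$$v_i=j_i\bigl(\lambda_iu_i+\epsilon_iP(\eta)u_i',\ R\,n_i\bigr),$$
where $\epsilon_i=0$ for $i\in T_0$ and $\epsilon_i=1$ otherwise. This vector vanishes nowhere. Using the frame of $i$, define
$$B_i=\{\,a=P_{S\setminus\sigma_i}(\eta)\,v_i,\ \ v_i\cdot b_1=P_{\sigma_i}(\eta)\,\}\subset F_1 .$$

**Claim 1.** *Over $\bar k$ the following hold.*

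*(i) Each $B_i$ is trivial, has codimension $12$, and meets $F_1^\circ$. The classes indexed by any basis generate $CH^{12}(F_1)$.*

*(ii) The $B_i$ with $i\in T_0$ are disjoint, and $F_1-\bigcup_{T_0}B_i$ is trivial.*

*(iii) No two $B_i$ meet over $R=0$, and no three meet anywhere.*

*Proof.* (i) The map $(\eta,\ \xi,\ v_i\cdot b_2):B_i\to\mathbb A^3$ is a fibration, and $B_i$ dominates the $(\eta,\zeta,\xi)$-space. This gives the first sentence.

By (2.2), $CH^{12}(F_1)$ is generated by the classes $e_s$ of $\{a=0,\ \eta=\theta_s\}$, whose sum is zero. In the flat family $\{a=tP_{S\setminus\sigma_i}v_i,\ t\,v_i\cdot b_1=P_{\sigma_i}\}$, the variety $B_i$ degenerates to $\sum_{s\in\sigma_i}e_s$.

It remains to see that $e_s$ does not depend on the frame. Two frames differ by an element of $SO_{24}(\bar k[z])$, which is joined to $1$ by a polynomial path. So they give the same class on $F_1^\circ$. By Proposition 4(a), the fibres of $F_1$ over the roots of $R$ have Chow groups only in codimensions $0$ and $12$. Hence $CH^{12}(F_1)\to CH^{12}(F_1^\circ)$ is injective.

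(ii) Here $v_i$ is a single unimodular vector depending only on $z$, so we may assume that it is the first unit vector. Let $\beta$ be the first coordinate of $b_1$, and put
$$\eta'=\eta-\beta,\qquad a'=a-\frac{P(\eta)-P(\eta')}{\beta}\,v_i .$$
The first equation of $F_1$ becomes $P(\eta')=a'\cdot b_1$. For $\sigma_i=\{s\}$ we get $B_i=\{a'=0,\ \eta'=\theta_s\}$. So $a'$ is a fibration from $F_1-\bigcup_{T_0}B_i$ to $\mathbb A^{12}$.

(iii) Over $R=0$ all frames give the same coordinates, and $v_i=(\lambda_i,\epsilon_iP,0,\dots,0)$. Where $P(\eta)\ne0$, the direction of $a$ separates any two $B_i$ not both indexed by $T_0$. Where $P(\eta)=0$, the first coordinates of $a$ and $b_1$ are $\lambda_iP_{S\setminus\sigma_i}$ and $P_{\sigma_i}/\lambda_i$. One of them is nonzero, so they separate the $B_i$ for general $\lambda_i$.

Over $R\neq0$, let $w$ be the component in $U$ of a point of $B_i$. Then
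$$w\psi p_i=P_{S\setminus\sigma_i}\cdot(*,\ Rn_i).$$
We claim that $w\neq0$. This is clear if $P_{S\setminus\sigma_i}\ne0$. Otherwise $a=0$, and (3.1) and (4.1) give $v_i\cdot b=A_1P_{\sigma_i}\neq0$. This number is the pairing of $w$ with a vector of $U$, so again $w\ne0$.

At a point of three of the $B_i$, the three vectors $\psi p_i$ are pairwise independent. So they satisfy a linear relation with nonzero coefficients. Since the $n_i$ are independent, all three $w\psi p_i$ vanish. Then $w=0$, a contradiction. ∎

**The second suspension.** Let $F_2$ be the twisted suspension of $F_1$ by a sum $W_2$ of two new blocks. Here $r=4$. Over a splitting field, $W_2=\mathbb V^2\otimes\mathbb V^*$, and its polar form is a tensor product of symplectic forms.

Apply Lemma 4(a) to $W_2$, with new general vectors $p_i$. We get admissible Lagrangians $\Lambda_i=\mathbb V^2\otimes l_i$, where $l_i$ is a unimodular covector killing $\psi p_i$.

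Let $\varpi=\{i,i'\}$ be a pair not contained in $T_0$, and put $J_\varpi=(B_i\cap B_{i'})_{\rm red}$. By Claim 1(iii), the $J_\varpi$ are pairwise disjoint and lie in $F_1^\circ$. Choose a decomposition $\mathbb V^2=E\perp E'$ into symplectic planes, and nonzero linear forms $\chi$ on $E$ and $\chi'$ on $E'$. The Lagrangian
$$\Lambda_\varpi=E\otimes l_i\ \oplus\ E'\otimes l_{i'}$$
is admissible. Put
$$K_\varpi=J_\varpi(\Lambda_\varpi)\cong J_\varpi\times E\times E'\times\mathbb A^m,\qquad g_\varpi=\chi+\chi'-1 .$$
The $K_\varpi$ are pairwise disjoint closed subschemes of $F_2$.

For $\varpi\subset T$, these data can be chosen over the fixed field $k_\varpi$ of the stabilizer of $\varpi$. Indeed, $k_\varpi$ splits $D$ by Proposition 1(a). Suppose that the stabilizer exchanges $i$ and $i'$, so that $k'=k_ik_{i'}$ is quadratic over $k_\varpi$. Then $\mathbb V^2$ is isomorphic to the trace of a symplectic plane over $k'$. So we can take $(E,l_i,\chi)$ and $(E',l_{i'},\chi')$ to be conjugate.

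We now impose the conditions $g_\varpi\in I_{K_\varpi}$ for all $\varpi\subset T$, with equivariantly chosen generators. By descent this gives a framed $k$-variety $F^\#$.

It is again a model. To see this, impose the same conditions on the ambient space $V_1\times W_2\times\mathbb A^m$ of $F_2^\circ$, where $V_1$ is the ambient space of $F_1^\circ$. The result is a fibration over $V_1$, because $g_\varpi$ is a non-constant affine function on $\Lambda_\varpi$.

Let $B_i^\#\subset F^\#$ be the preimage of $B_i(\Lambda_i)$, for $i\in T$.

**Claim 2.** *The $B_i^\#$ are pairwise disjoint trivial subvarieties of codimension $16$.*

*Proof.* By Claim 1(iii) and Proposition 4(a), $B_i(\Lambda_i)$ and $B_{i'}(\Lambda_{i'})$ do not meet over $R=0$. Elsewhere $\Lambda_i\cap\Lambda_{i'}=0$. So their intersection is supported on $J_\varpi\times0\times0\times\mathbb A^m\subset K_\varpi$. There $g_\varpi=-1$, so it has empty preimage in $F^\#$.

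The scheme $K_\varpi$ meets $B_i(\Lambda_i)$ only if $i\in\varpi$. The intersection is then $J_\varpi\times E\times\mathbb A^m$, on which $g_\varpi=\chi-1$ is a coordinate. Hence $B_i^\#\to B_i$ is a fibration, and the codimension is as stated. ∎

## §5. Triviality over the algebraic closure

**Proposition 5.** *Over $\bar k$ we have $F^\#-\bigcup_{i\in T}B_i^\#\sim\mathrm{pt}$.*

*Proof.* Let $\widehat F$ be obtained from $F_2$ by imposing $g_\varpi\in I_{K_\varpi}$ for all pairs $\varpi\subset\mathcal T$ not contained in $T_0$. As in Claim 2, the preimages $\widehat B_i$ of the $B_i(\Lambda_i)$ are disjoint, trivial and of codimension $16$. For $T'\subset\mathcal T$ put
$$X(T')=\widehat F-\bigcup_{i\in T'}\widehat B_i .$$

First we show that a condition with $\varpi\not\subset T'$ can be dropped from $X(T')$ without changing its class under $\sim$. Say $i\in\varpi\setminus T'$. Consider the variety defined by all the other conditions. The preimage of $K_\varpi$ in it is, up to affine space factors,
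$$J_\varpi\times E\times E'\qquad\text{or}\qquad J_\varpi\times E\times(E'-0).$$
In both cases $g_\varpi$ is a coordinate, because of the factor $E$. So Lemma 2 applies. It follows that
$$X(T)\sim F^\#-\bigcup_T B_i^\#,\qquad X(T_0)\sim F_2-\bigcup_{T_0}B_i(\Lambda_i).$$
The $\Lambda_i$ with $i\in T_0$ are all equal, say to $\Lambda_0$. So the last variety is a suspension of $F_1-\bigcup_{T_0}B_i$. By Claim 1(ii), $X(T_0)\sim\mathrm{pt}$.

Next we show that the $[\widehat B_i]$ with $i\in T'$ generate $CH^{16}(\widehat F)$ whenever $T'$ indexes a basis. By Claim 1(i) and (2.2), the $[B_i(\Lambda_0)]$ generate $CH^{16}(F_2)$. Moving $p_i$ along a line shows that $[B_i(\Lambda_i)]=[B_i(\Lambda_0)]$ on $F_2^\circ$. By Proposition 4(a), applied twice, the fibres of $F_2$ over the roots of $R$ have Chow groups only in codimensions $0$, $4$ and $16$. So the equality holds on $F_2$. Finally, pull-back to $\widehat F$ is surjective by Lemma 2.

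Now let $T'\cup\{i\}$ and $T'\cup\{i'\}$ be consecutive bases in the chain from $T_0$ to $T$. Apply Proposition 3 to $Y=X(T')$ and the preimages of $\widehat B_i$ and $\widehat B_{i'}$. It shows that $X(T'\cup\{i\})\sim\mathrm{pt}$ implies $X(T'\cup\{i'\})\sim\mathrm{pt}$. By induction, $X(T)\sim\mathrm{pt}$. ∎

*Proof of the Theorem.* By Proposition 5, all sufficiently high suspensions of $F^\#-\bigcup_TB_i^\#$ are trivial over $\bar k$. Let $W_3$ be the double of the double of a large sum of new blocks. Let $F_3$ be the twisted suspension of $F^\#$ by $W_3$. By Claim 2 and Proposition 4(b), we get a $k$-variety
$$X_1=F_3-\bigcup_{i\in T}B_i^\#(\Lambda'_i)$$
that is trivial over $\bar k$. So some $X_2=X_1\times\mathbb A^j$ is a form of an affine space.

The open set $X_2^\circ$ maps to the quadric bundle $H=\sum m_j\,\mathrm{Nrd}(w_j)$, where the sum runs over the blocks of all three suspensions. By Proposition 2, $X_2$ has no point over $k\Omega((\varepsilon))$.

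The field $k$ is a finitely generated regular extension of $\mathbb Q$. Write it as a finite extension of $\mathbb Q(t_1,\dots,t_d)$, and let $X$ be the Weil restriction of $X_2$. Then $X$ is a form of an affine space, and
$$X\bigl(\Omega(t_1,\dots,t_d)((\varepsilon))\bigr)=X_2\bigl(k\Omega((\varepsilon))\bigr)=\emptyset .\qquad∎$$

*Proof of the Corollary.* (1) Let $x_0,\dots,x_m$, with $m\geq d$, be local parameters at a closed point of a smooth variety with function field $K$. Put $\varepsilon=x_0$ and $t_j=x_j/x_0$. Then $K$ embeds, over $\mathbb Q(t_1,\dots,t_d)$, in a field of the form $\Omega(t_1,\dots,t_d)((\varepsilon))$. So $X(K)=\emptyset$.

(2) Let $L/K$ be a finite Galois extension over which $X$ becomes an affine space. The group $\mathrm{Gal}(L/K)$ acts on the affine space $R_{L/K}X_L$, and its set of rational fixed points is $X(K)$. Over $\overline K$ it acts by permuting the factors of a power of $\mathbb A^n$.

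(3) Spread out $X$ and its trivialization over a dense open subset of $\mathbb C^d$. ∎
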